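\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Locally free actions of non-unimodular\\ Lie groups in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\GA{\mathrm{GA}}
\def\PSL{\mathrm{PSL}(2,\RR)}
\def\wSL{\widetilde{\mathrm{PSL}}(2,\RR)}
\def\psl{\mathfrak{sl}_2(\RR)}
\def\ga{\mathfrak{ga}}
\def\fg{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fo{\mathfrak{o}}
\def\fq{\mathfrak{q}}
\def\fr{\mathfrak{r}}
\def\bsl{\backslash}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
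\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\begin{document}
\maketitle

\noindent
{\bf Abstract:}
We study smooth locally free actions of non-unimodular Lie groups on closed oriented manifolds, with orbits of codimension one. We classify those which preserve a probability measure but no volume, and we show that those which preserve no probability measure are induced from volume-preserving ones. In particular, a simply connected non-unimodular solvable group has such an action without invariant volume if and only if it is the direct product of the affine group and a group with a lattice.

\section{Introduction}

A non-unimodular Lie group has no lattice, so the orbits of a locally free action on a closed manifold have codimension at least one. The smallest such group is the group $\GA$ of maps $x\mapsto \kappa x+b$ with $\kappa>0$. Ghys \cite{Gh} proved that its volume-preserving actions in dimension three are homogeneous. Asaoka \cite{As} discovered actions without invariant volume and classified them. The aim of this paper is to extend Asaoka's classification to all non-unimodular groups, in all dimensions.

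All manifolds, actions and volumes are of class $C^\infty$. Let $G$ be a connected Lie group. Passing to the universal cover, we assume that it is simply connected. By a {\it codimension-one action} we mean a locally free right action of $G$ on a closed, connected, oriented manifold $M$ of dimension $\dim G+1$. Two actions are {\it conjugate} if they differ by a diffeomorphism and an isomorphism of groups. An action is {\it homogeneous} if it is conjugate to the action by right translations on $\Pi\bsl H$, where $H$ is a Lie group containing $G$ and $\Pi$ is a cocompact lattice.

For a cocompact lattice $\Gamma$ of $\wSL$, put $M_\Gamma=\Gamma\bsl\wSL$. Let $\rho_0$ be the homogeneous action of $\GA\subset\wSL$ on $M_\Gamma$, and $\cF_\Gamma$ its orbit foliation. The three-dimensional theory can be summarized as follows.

\begin{thm}[\cite{Gh}, \cite{As}]\label{thm:As}
For each $\Gamma$, there are a convex open neighborhood $\Delta_\Gamma$ of $0$ in $H^1(M_\Gamma,\RR)$ and a family $(\rho_a)_{a\in\Delta_\Gamma}$ of $\GA$-actions with orbit foliation $\cF_\Gamma$, such that $\rho_a$ preserves a volume if and only if $a=0$. Any codimension-one action of $\GA$ is conjugate to some $\rho_a$, or to a homogeneous action on a quotient of the three-dimensional group $\mathit{Solv}$.
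\end{thm}

In higher dimensions, volume-preserving actions were studied by Belliart and Birembaux \cite{BB}, Belliart \cite{Be}, and Yamakawa and Tsuchiya \cite{YT}, and they are known to be homogeneous for several classes of groups. In another direction, Arosemena Serrato \cite{Ar} recently classified codimension-one actions of simple groups of higher rank, which are unimodular. We consider the following problem.

\begin{prob}
Find the codimension-one actions of non-unimodular Lie groups which have no invariant volume.
\end{prob}

There are two constructions. The first is a twisted form of the direct product (cf.\ \cite[Example 3.4]{IMM}). Let $\Lambda$ be a cocompact lattice of a simply connected Lie group $K$. The compact group $C=N_K(\Lambda)/\Lambda$ acts on $\Lambda\bsl K$ from the left. Take a homomorphism $\sigma:\Gamma\to C$ and an element $v$ of the Lie algebra of $C$ fixed by $\Ad\sigma(\Gamma)$. Then $\GA\times K$ acts on $\Gamma\bsl(\wSL\times(\Lambda\bsl K))$ by
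\[
[z,q]\cdot(g,k)=\bigl[\tilde\rho_a(z,g),\ \exp(\chi(g)v)\,q\,k\bigr],
\]
where $\tilde\rho_a$ is the lift of $\rho_a$ and $\chi=\log\det\Ad$. We call this action a {\it twisted product over $\rho_a$}.

The second is induction. If a cocompact closed subgroup $G'$ of $G$ acts on $M'$, then $G$ acts on $(M'\times G)/G'$. For example, a lattice of $\RR^2\ltimes\RR^3$ defined by a totally real cubic field gives a homogeneous action of $\RR^2\ltimes\RR^2\cong\GA\times\GA$. The induced action of $\PSL\times\GA$ has $\RR P^1$ as a factor, and so it preserves no probability measure.

We show that there are no other examples.

\begin{Mthm}
Let $\rho$ be a codimension-one action of a simply connected non-unimodular Lie group $G$. Then every orbit is dense, the orbit foliation is transversely projective, and exactly one of the following holds.
\begin{enumerate}
\item $\rho$ preserves a volume.
\item $G$ is a direct product $\GA\times K$, and $\rho$ is conjugate to a twisted product over $\rho_a$ for some $\Gamma$ and some $a\in\Delta_\Gamma\setminus\{0\}$.
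\item $\rho$ preserves no probability measure, and it is induced from a volume-preserving action of a cocompact closed subgroup which contains the radical of $G$.
\end{enumerate}
\end{Mthm}

In the second case, the conjugacy class of $\rho_a$ is determined by $\rho$. The third case does not occur for amenable groups, and we obtain

\begin{cor}\label{cor:amenable}
A simply connected non-unimodular amenable Lie group has a codimension-one action without invariant volume if and only if it is isomorphic to $\GA\times K$, where $K$ has a cocompact lattice.
\end{cor}

The next corollary is due to Ghys \cite{Gh} when $G=\GA$.

\begin{cor}\label{cor:betti}
If $H^1(M,\RR)=0$, then any codimension-one action of a non-unimodular Lie group on $M$ preserves a volume.
\end{cor}

We do not classify the actions in the first case for general $G$, but we can say more when $G$ is {\it completely solvable}, i.e., its adjoint representation is triangular over $\RR$. We call $\rho$ an {\it extension of $\rho_a$} if $G$ has a connected normal subgroup $K$ with $G/K\cong\GA$ whose orbits are the fibers of a fibration $M\to M_\Gamma$, and the action on the base is $\rho_a$.

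\begin{thm}\label{thm:solvable}
Any codimension-one action of a non-unimodular completely solvable group is homogeneous, or a twisted product over some $\rho_a$ with $a\neq0$, or an extension of $\rho_0$.
\end{thm}

In particular, all such actions are homogeneous if $\GA$ is not a quotient of $G$. For volume-preserving actions, this overlaps with the results of \cite{BB,Be,YT}. The last alternative cannot be omitted.

\begin{thm}\label{thm:example}
There is a five-dimensional non-unimodular completely solvable group with a codimension-one action which preserves a volume and is not homogeneous.
\end{thm}

We use Theorem \ref{thm:As} as an input. Its proof relies on Anosov flows, whereas an action of a general group need not contain any. Instead, we use the fact that $G$ acts by similarities on the space of integrable sections of the conormal bundle.

The paper is arranged as follows. Section \ref{sec:foliation} collects basic properties of the orbit foliation, and Section \ref{sec:affine} provides a tool for constructing smooth invariant objects. In Section \ref{sec:volume}, we show that an action without invariant volume is either induced or an extension of some $\rho_a$. These extensions are classified in Section \ref{sec:extension}. Theorems \ref{thm:solvable} and \ref{thm:example} are proved in the appendices.

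\section{The orbit foliation}\label{sec:foliation}

In this section, we prove that the action is minimal, estimate its holonomy, and associate a fibration with each normal subgroup.

Fix a codimension-one action $\rho$ of a non-unimodular group $G$ on $M$. We write $pg$ for $\rho(p,g)$ and regard elements of the Lie algebra $\fg$ as vector fields on $M$. Let $R$ be the radical and $N$ the nilradical. Ideals and the corresponding connected subgroups are denoted by the same letter.

A {\it character} is a homomorphism $G\to\RR$, or its differential. We call it {\it closed} if it is the restriction to $\fg$ of a smooth closed one-form on $M$. The modular character $\chi=\log\det\Ad$ is non-zero. Since a character is determined by its restriction to $\fr$, we can fix $X\in\fr$ with $\chi(X)=1$ so that
\begin{equation}\label{eqn:choice}
\text{if $\chi$ is not closed, then every closed character vanishes on $X$.}
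\end{equation}
Put $X^t=\exp(tX)$. Let $\fg_{<c}$ be the sum of the generalized eigenspaces of $\ad X$ for the eigenvalues with real part less than $c$, and define $\fg_{\leq c}$ similarly. Since $[X,\fg]\subset\fn$, we have $\fg_{<0}\subset\fn$ and $\fg=\fg_{\leq0}+\fn$.

Let $\cF$ be the orbit foliation and $\nu=TM/T\cF$. We use $\omega$ for a nowhere vanishing section of $\nu^*$ and $Y$ for a vector field with $\omega(Y)=1$. They will be changed when convenient. Define $J$ by $g^*\omega=J(\cdot,g)\,\omega$. A basis of $\fg$ gives a leafwise volume $\Omega$ with $g^*\Omega=e^{-\chi(g)}\Omega$. Hence the norm $\|u\|=\int_M|u\wedge\Omega|$ on sections of $\nu^*$ satisfies
\begin{equation}\label{eqn:similarity}
\|g^*u\|=e^{\chi(g)}\|u\|.
\end{equation}

\subsection{Minimality}

Following the idea of \cite{Gh}, we count the ends of leaves.

\begin{prop}\label{prop:minimal}
Every orbit is dense.
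\end{prop}
\begin{proof}
An orbit has the form $\Lambda\bsl G$ with $\Lambda$ discrete. Let $H$ be the closure of $\Lambda R$. Its identity component $H^0$ is solvable by Auslander's theorem \cite[Theorem 8.24]{Ra}. It is not unimodular, since $\ad X$ has trace one on every subalgebra containing $\fr$. So $\Lambda\bsl G$ fibers over $H\bsl G$, and the fiber $F=(\Lambda\cap H^0)\bsl H^0$ is a connected non-compact solvmanifold. By \cite{AT}, $F$ is a vector bundle of positive rank over a closed manifold. Thus $H^0_c(F,\RR)=0$ and $\dim H^1_c(F,\RR)\leq1$. The Leray spectral sequence gives $\dim H^1_c(\Lambda\bsl G,\RR)\leq1$.

Therefore every leaf is non-compact and has at most two ends. A minimal set other than $M$ would be exceptional. By Duminy's theorem \cite{CC}, its semiproper leaves would have a Cantor set of ends.
\end{proof}

\subsection{A transverse measure}

Let $|g|$ be the distance from $e$ to $g$ for a left-invariant metric on $G$. We fix an $R$-invariant probability measure $\mu$ on $M$ such that
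\[
e^{-C|g|}\mu\leq g_*\mu\leq e^{C|g|}\mu\qquad(g\in G)
\]
for some $C$. If $\rho$ has an invariant probability measure, we take that one. Otherwise, we take an $R$-invariant one $\mu_0$, which exists by amenability, and normalize $\int e^{-C|g|}g_*\mu_0\,dg$, where $dg$ is the right Haar measure and $C$ is large. By minimality, $\mu$ has full support.

For a short transversal $I$ and a small ball $B\subset G$, the map $(x,g)\mapsto xg$ is a chart $I\times B\to M$. In this chart, $\mu=\varrho(x,g)\,dm(x)\,dg$, where $\varrho(x,e)=1$ and $\log\varrho$ is $C$-Lipschitz in $g$. This defines a measure $m$ on every transversal. A holonomy map has the form $h(x)=xg(x)$, and we call it the holonomy along $g(p)$ at $p$. The left translation by $g$ multiplies $dg$ by $e^{\chi(g)}$. So, if $g(x)=rg'(x)$ with a constant $r\in R$, then
\begin{equation}\label{eqn:RN}
\frac{d(h^*m)}{dm}(x)=e^{\chi(r)+O(|g'(x)|)}.
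\end{equation}
If $\mu$ is $G$-invariant, this derivative is exactly $e^{\chi(g(x))}$.

By an {\it interval} we mean a compact segment of an orbit of $Y$. By compactness, the measures of the intervals of any given length lie between two positive constants. Since $m(\{pX^t\})=e^tm(\{p\})$, there are no atoms. Hence the length of an interval is small if and only if its measure is small, uniformly on $M$.

\begin{lemma}\label{lemma:contraction}
There are $\epsilon>0$ and a neighborhood $O$ of $X^{-1}$ with the following properties. For $p\in M$ and $g_1,\dots,g_n\in O$, the holonomy along $g_1\cdots g_n$ is defined on the interval of radius $\epsilon$ about $p$, and the length of its image tends to zero uniformly as $n\to\infty$. For any $\delta>0$, there is $C_\delta$ such that $J(p,g_1\cdots g_n)\leq C_\delta e^{\delta n}$.
\end{lemma}
\begin{proof}
By (\ref{eqn:RN}), we can choose $O$ and $\epsilon_0$ so that the holonomy along $g\in O$ multiplies $m$ by at most $e^{-1/2}$ on intervals shorter than $\epsilon_0$. Choose $\epsilon$ so that any interval of length $2\epsilon$ has smaller measure than any interval of length $\epsilon_0$. By induction, the $n$-th image $I_n$ satisfies $m(I_n)\leq e^{-n/2}m(I_0)$. So its length $|I_n|$ tends to zero uniformly. The logarithm of the derivative of $I_0\to I_n$ oscillates by at most $C\sum_{k<n}|I_k|=o(n)$, which gives the last claim.
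\end{proof}

\subsection{Fibrations associated with normal subgroups}

\begin{lemma}\label{lemma:fibration}
Let $L$ be a connected normal subgroup of $G$. There is a $G$-equivariant fibration $M\to Z_L$ with connected fibers such that the smooth $L$-invariant functions are exactly the pull-backs of smooth functions on $Z_L$. Either $G$ is transitive on $Z_L$, or every fiber is contained in an orbit.
\end{lemma}
\begin{proof}
Let $V_p\subset T_pM$ be the common kernel of the differentials of the smooth $L$-invariant functions. The distribution $V$ is $G$-invariant. The set where its dimension is minimal is open and invariant, so it is $M$. Hence finitely many $L$-invariant functions define a map of constant rank whose differential has kernel $V$. The leaves of $V$ are the components of its level sets, so they are compact and have no holonomy. By Reeb stability, they are the fibers of a fibration. The set $\{p\mid V_p\subset T_p\cF\}$ is closed and invariant. If it is not $M$, then it is empty and all orbits in $Z_L$ are open.
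\end{proof}

Suppose that $L$ preserves a volume. The Jacobian of any $g\in G$ is then $L$-invariant, and hence constant on fibers. So the fiberwise average $E:C^\infty(M)\to C^\infty(Z_L)$ commutes with $G$. In particular, $E(\xi f)=0$ for $\xi\in\fl$.

Put $\fo=\mathrm{Der}(\fl)/\ad\fl$, and let $\psi:\fg\to\fo$ be the natural homomorphism. The next lemma is an analogue of the closedness of the basic mean curvature of a Riemannian foliation \cite{Al}.

\begin{lemma}\label{lemma:flat}
Suppose that $\chi(\fl)=0$, that $L$ preserves $\omega$, and that $[Y,\xi]$ is tangent to $\fl$ for all $\xi\in\fl$. Then $\psi$ extends to a smooth $\fo$-valued one-form $A$ on $M$ which is flat, i.e., $dA(\zeta,\zeta')+[A(\zeta),A(\zeta')]=0$. In particular, the character $\zeta\mapsto\tr(\ad\zeta|_\fl)$ is closed.
\end{lemma}
\begin{proof}
Consider the vector fields $\zeta$ which preserve the distribution $\fl$, and define $B_\zeta:M\to\mathrm{End}(\fl)$ by $B_\zeta\xi=[\zeta,\xi]$. The Jacobi identity gives
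\begin{align*}
B_\zeta[\xi,\xi']&=[B_\zeta\xi,\xi']+[\xi,B_\zeta\xi']+(\xi B_\zeta)\xi'-(\xi'B_\zeta)\xi,\\
B_{[\zeta,\zeta']}&=\zeta B_{\zeta'}-\zeta'B_\zeta+[B_\zeta,B_{\zeta'}],
\end{align*}
where the brackets on the right are pointwise. By the first formula, $EB_\zeta$ takes values in $\mathrm{Der}(\fl)$. Let $A$ be the one-form such that $A|_\fg=\psi$ and $A(Y)$ is the class of $EB_Y$.

Any $\zeta$ as above is a combination of $Y$ and elements of $\fg$ with $L$-invariant coefficients, plus a field tangent to $\fl$. Since $B_{f\zeta}\xi=fB_\zeta\xi-(\xi f)\zeta$, the last summand contributes an inner derivation to $EB_\zeta$, and $A(\zeta)$ is the class of $EB_\zeta$. For $\zeta\in\fg$, the function $B_\zeta$ is constant and $\zeta$ commutes with $E$. Averaging the second formula, we obtain the flatness equation for $\zeta\in\fg$ and all $\zeta'$. This suffices, because $\cF$ has codimension one. Finally, the trace is defined on $\fo$ since $\chi(\fl)=0$, and $\tr A$ is closed.
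\end{proof}

\section{Invariant sections of affine bundles}\label{sec:affine}

In this section, we study the action of $G$ on integrable sections of affine bundles. Fixed points of affine actions on spaces of forms were used by Ghys \cite{Gh} for $\GA$.

Let $\cA$ be a smooth affine bundle over $M$ on which $G$ acts by automorphisms covering $\rho$, and let $\cE$ be the associated vector bundle. By pull-back, $G$ acts continuously from the left on the $L^1$ sections of $\cA$. We say that $\cA$ has {\it rate} $c>0$ if $\|(X^{-t})^*u\|\leq Ce^{-ct}\|u\|$ for all $t\geq0$ and all $L^1$ sections $u$ of $\cE$. Then there is a unique $L^1$ section $\alpha$ of $\cA$ fixed by all $X^t$. We say that $\xi\in\fg$ fixes a section if its one-parameter subgroup does.

The second assertion below is a form of the Mautner phenomenon \cite{Mo}, and the third comes from an inequality of Lasota--Yorke type.

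\begin{prop}\label{prop:section}
Suppose that $\cA$ has rate $c$.
\begin{enumerate}
\item $\fg_{<c}$ fixes $\alpha$.
\item If $\xi\in\fg$ fixes $\alpha$, acts isometrically on $L^1$ sections, and $\ad\xi$ is nilpotent, then the ideal generated by $\xi$ fixes $\alpha$.
\item The closed convex hull of the $G$-orbit of $\alpha$ contains a smooth section $\bar\alpha$. In particular, any ideal which fixes $\alpha$ fixes $\bar\alpha$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a smooth section $\alpha_0$. Then $\alpha_t=(X^{-t})^*\alpha_0$ converges to $\alpha$, and its Lie derivative is
\begin{equation}\label{eqn:Lie}
\cL_\xi\alpha_t=(X^{-t})^*\cL_{\Ad(X^t)\xi}\,\alpha_0.
\end{equation}
Its norm is at most $Ce^{-ct}|\Ad(X^t)\xi|$, which tends to zero for $\xi\in\fg_{<c}$. This proves the first assertion.

Let $H$ be the stabilizer of $\alpha$, and take $\xi$ as in the second assertion. The Lie algebra $\RR\xi+\fn$ is nilpotent. Since $\fg=\fg_{\leq0}+\fn$, the corresponding simply connected group is transitive on the simply connected manifold $G/H^0$. So $G/H^0$ is a Euclidean space on which this group acts polynomially. The continuous function $gH^0\mapsto\|g^*\alpha-\alpha\|$ is invariant under $\exp(s\xi)$ and has an isolated zero at the base point. The component of a small sublevel set containing this point is a bounded invariant neighborhood. Since bounded polynomial curves are constant, $\xi$ vanishes on this neighborhood. By analyticity, $\xi$ lies in the kernel of the action on $G/H^0$, which is an ideal.

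We prove the third assertion. Shrinking $O$ in Lemma \ref{lemma:contraction}, we may assume that $(g_1\cdots g_n)^*$ has norm at most $C\theta^n$ on $L^1$ sections of $\cE$ for all $g_i\in O$, where $\theta<1$. Take a smooth probability density $\varphi$ with compact support in $O$. The affine operator $P=\int g^*\varphi(g)\,dg$ has a unique fixed point $\bar\alpha=\lim P^n\alpha$. Let $P_0$ be its linear part. Then
\[
u:=\bar\alpha-\alpha_0=\sum_{n\geq0}P_0^nu_0,\qquad u_0=P\alpha_0-\alpha_0.
\]

We differentiate sections of $\cE$ by a fixed connection. Consider the operators $T_Aw(p)=\int A(p,g)w(pg)\,dg$ with smooth compactly supported kernels $A$. Each $P_0^n$ is of this form. The differential of $g$ sends $Y$ to $J(p,g)Y$ modulo $T\cF$, and derivatives of $w$ along $\cF$ can be removed by integration by parts in $g$. Hence
\begin{equation}\label{eqn:parts}
\xi T_A=T_{A'}\quad(\xi\in\fg),\qquad YT_A=T_{JA}Y+T_{A''}
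\end{equation}
for suitable kernels $A'$ and $A''$. With Lemma \ref{lemma:contraction}, this gives
\[
\|Y^kP_0^nw\|\leq C\theta^n(C_\delta e^{\delta n})^k\|Y^kw\|+C_{n,k}\sum_{j<k}\|Y^jw\|.
\]
For given $k$, we can choose $\delta$ and $n$ so that the first coefficient is less than $1/2$. By induction on $k$, the sequence $\|Y^kP_0^nu_0\|$ decays exponentially. So $Y^ku$ is integrable for every $k$. By (\ref{eqn:parts}), all derivatives of $u=u_0+P_0u$ are integrable, and therefore $u$ is smooth.
\end{proof}

\begin{lemma}\label{lemma:form}
Suppose that $\cE=\nu^*$, that $\alpha$ is not $G$-invariant, and that an ideal $\fl$ fixes $\alpha$. Then $\chi(\fl)=0$, and $\omega$ can be chosen $L$-invariant. In particular, $L$ preserves a volume.
\end{lemma}
\begin{proof}
By the uniqueness of $\alpha$, the section $\bar\alpha$ is not $G$-invariant. So the differences $g^*\bar\alpha-\bar\alpha$ span a non-zero $G$-invariant space of smooth $L$-invariant sections of $\nu^*$. Equation (\ref{eqn:similarity}) implies $\chi(\fl)=0$. By minimality, finitely many of these sections $u_i$ have no common zero. Put $\omega=(\sum u_i^2)^{1/2}$.
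\end{proof}

Let $\fq$ be the ideal generated by $\fg_{<0}$. We will use the following bundles.
\begin{itemize}
\item The sections of $\cA_\chi$ are the one-forms which extend $\chi$. Since $\cL_\xi=i_\xi d$ on them, a smooth section is $G$-invariant if and only if it is closed.
\item The sections of $\cA_\nu$ are the connections on $\nu$ which extend the Bott connection. A smooth invariant section is flat, and so makes $\cF$ transversely affine.
\item For an ideal $\fl\supset\fq$, the sections of $\cA(\fl)$ are the splittings of $TM/\fl\to\nu$.
\end{itemize}
The first two have $\cE=\nu^*$ and rate $1$. The third has $\cE=\nu^*\otimes(\fg/\fl)$ and rate $1/2$, since $\Ad(X^{-t})$ grows at most polynomially on $\fg/\fl$. In each case, $\fg_{<0}$ consists of ad-nilpotent elements which act isometrically. Hence
\begin{equation}\label{eqn:q}
\fq+\fg_{\leq0}\text{ fixes $\alpha$ for each of these bundles.}
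\end{equation}

\section{Existence of an invariant volume}\label{sec:volume}

The argument depends on whether the modular character is closed. We treat the non-closed case in Subsection \ref{sec:nonclosed}, the closed case with an invariant measure in Subsection \ref{sec:closed}, and the remaining case in Subsection \ref{sec:induced}.

\subsection{Non-closed modular character}\label{sec:nonclosed}

\begin{prop}\label{prop:nonclosed}
If $\chi$ is not closed, then $\cF$ is transversely projective, and one of the following holds.
\begin{enumerate}
\item $\rho$ is an extension of some $\rho_a$.
\item $\rho$ preserves a volume and $G$ is not amenable.
\end{enumerate}
\end{prop}
\begin{proof}
The section $\alpha$ of $\cA_\chi$ is not $G$-invariant, for otherwise $\alpha=\bar\alpha$ would be smooth and closed. By (\ref{eqn:q}) and Lemma \ref{lemma:form}, we can choose $\omega$ to be $Q$-invariant. The smooth $Q$-invariant section of $\cA(\fq)$ then gives a field $Y$ as in Lemma \ref{lemma:flat}. So the character $\tr(\ad|_\fq)$ is closed, and it vanishes on $X$ by (\ref{eqn:choice}).

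Thus the eigenvalues of $\ad X$ on $\fg/\fq$ have non-negative real parts and their sum is $1$. One of them has real part at least $1$, because $\fq+\fg_{<1}$ fixes $\alpha$ and $\fg$ does not. Hence $1$ is a simple eigenvalue and the others have real part zero. Let $S$ be an eigenvector for $1$. Then $\fg/\fq$ is the semi-direct product of the image of $\fg_{\leq0}$ and the ideal $\RR S$. Let $\fk$ be the set of elements of $\fq+\fg_{\leq0}$ which commute with $S$ modulo $\fq$. It is an ideal, and $\fg/\fk\cong\ga$ has the basis $X,S$ with $[X,S]=S$. By (\ref{eqn:q}) and Lemma \ref{lemma:form}, we have $\chi(\fk)=0$ and may assume that $K$ preserves $\omega$. We apply Lemma \ref{lemma:fibration} to $K$.

\medskip\noindent
{\it Case 1: the fibers are contained in orbits.}
Their tangent spaces are subspaces $V_p$ of $\fg$ which contain $\fk$ and satisfy $V_{pg}=\Ad(g^{-1})V_p$. Suppose that $V_p\neq\fk$. The limit of $\Ad(\exp sS)V_p$ as $s\to\infty$ contains $S$. So the closed invariant set $\{p\mid V_p\supset\ker\chi\}$ is non-empty, and it is $M$. Then $X^t$ multiplies the volume of each fiber by $e^{-t}$, which contradicts the compactness of $Z_K$.

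Hence the fibers are the $K$-orbits, and $Z_K$ carries a codimension-one action of $\GA$. For the homogeneous actions on quotients of $\mathit{Solv}$, the modular character is closed. So the action on $Z_K$ is conjugate to some $\rho_a$ by Theorem \ref{thm:As}. The foliation $\cF$ is the pull-back of the transversely projective foliation $\cF_\Gamma$.

\medskip\noindent
{\it Case 2: $G/K$ is transitive on $Z_K$.}
A cocompact closed subgroup of $\GA$ contains $\exp\RR S$. So $Z_K$ is a point or a circle, on which $S$ vanishes and $X$ generates rotations. The divergences of $X$ and $S$ with respect to $\omega\wedge\Omega$ are functions on $Z_K$. We have $\int(\dv S)^2=-\int S(\dv S)=0$. Take a function $u$ on $Z_K$ such that $\dv X-Xu$ is constant. All elements of $\fg$ have constant divergence with respect to $e^{-u}\omega\wedge\Omega$, so this volume is invariant. We replace $\omega$ by $e^{-u}\omega$.

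The smooth $K$-invariant section of $\cA(\fk)$ gives a field $Y$ which commutes with $\fk$ modulo fields tangent to $\fk$. Modulo such fields,
\[
[X,Y]\equiv-Y+f_1X+f_2S,\qquad[S,Y]\equiv b_1X+b_2S
\]
with functions $f_j,b_j$ on $Z_K$. Solve $Xu_j+ju_j=-f_j$ on $Z_K$ and add $u_1X+u_2S$ to $Y$. Then $f_1=f_2=0$. The Jacobi identity gives $Xb_1=0$ and $Xb_2+b_2=0$, so $b_1$ is constant and $b_2=0$. If $b_1$ were zero, the extension of $\chi$ vanishing on $Y$ would be closed. Hence $X,S,Y$ span a copy of $\psl$ modulo $\fk$, and the $K$-orbits form a Lie foliation.

By \cite{Fe}, its developing map $\tilde M\to\wSL$ is a fibration with connected fibers, equivariant under a homomorphism from $\pi_1(M)$ onto a subgroup $\Pi'$. In particular, $\cF$ is transversely projective. The manifold $\overline{\Pi'}\bsl\wSL$ is a quotient of $Z_K$, so $S$ vanishes on it. Thus the Lie algebra of $\overline{\Pi'}$ contains all conjugates of $S$, and $\Pi'$ is dense. The orbit relation of a countable dense subgroup on $\wSL$ is not amenable for the Haar measure \cite{CG,Zi}. On an open set meeting all its classes, this relation is the orbit relation of $K$ restricted to a transversal. Therefore $K$ is not amenable, and neither is $G$.
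\end{proof}

\subsection{Closed modular character}\label{sec:closed}

We need two results on one-dimensional maps. By Sternberg's theorem, a smooth germ is smoothly linearizable at a hyperbolic fixed point. By Herman's theorem \cite[Chapitre VII]{He}, a smooth circle diffeomorphism with irrational rotation number has a sequence of positive iterates converging to the identity in the $C^1$ topology. They are combined by a well-known renormalization (see, e.g., \cite{Re}).

\begin{prop}\label{prop:closed}
Suppose that $\chi$ is closed and $\rho$ preserves a probability measure. Then $\rho$ preserves a volume and $\cF$ is transversely affine. Moreover, the developing map $D:\tilde M\to\RR$ is a trivial fibration whose fibers are leaves.
\end{prop}
\begin{proof}
Let $\tilde\chi$ be a closed extension of $\chi$, and $F$ a primitive on the universal cover $\tilde M$. Choose $Y$ in $\ker\tilde\chi$. The transverse measure $e^{-F}m$ on $\tilde M$ is holonomy invariant. By integration, it defines a continuous function $D$ which is constant on leaves and strictly increasing along $Y$. Since $F$ is constant along $Y$, the function $D$ maps each orbit of $Y$ onto $\RR$. So $\tilde M$ is the product of $\RR$ and any level set of $D$, and each level set is a single leaf. The leaf space is therefore a smooth line, which $D$ maps homeomorphically onto $\RR$. For $\gamma\in\pi_1(M)$,
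\begin{equation}\label{eqn:slope}
D\circ\gamma=\ell_\gamma\circ D,\qquad\ell_\gamma\in\GA,\qquad\ell_\gamma'=e^{-(F\circ\gamma-F)}.
\end{equation}
It suffices to show that $D$ is a smooth coordinate on the leaf space. Indeed, $\omega=e^FdD$ then descends to $M$ and satisfies $g^*\omega=e^{\chi(g)}\omega$.

The group $\Pi'=\{\ell_\gamma\}$ acts minimally on $\RR$. It contains a homothety, since $\tilde\chi$ has no zeros and so is not exact. Hence $\Pi'$ is non-abelian, and its translation subgroup $T$ is dense in $\RR$.

First, we find a subgroup $\ZZ^2$ of $\Pi'$ which acts freely on an invariant open interval $I\subset\RR$. This is clear if $T$ has rank at least two. If the group of slopes is cyclic, then $\tilde\chi$ defines a fibration over the circle and $T$ is a quotient of the fundamental group of the fiber. So $T$ is finitely generated, and its rank is at least two. Suppose then that $T$ has rank one and the group of slopes is not cyclic. All slopes are rational. Choose the origin so that $\Pi'$ contains $y\mapsto\kappa y$ with $\kappa\neq1$. Taking commutators with this map, we see that the orbit of $0$ lies in $(\kappa-1)^{-1}T$. The subgroup $T$ has finite index in this group. So the stabilizer of $0$ has finite index in the group of slopes, and we can take $I=(0,\infty)$.

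The quotient of $I$ by one generator of $\ZZ^2$ is a circle, on which the other acts with irrational rotation number. By Herman's theorem, there are non-trivial elements $\tau_n\in\ZZ^2$ which converge to the identity in the $C^1$ topology on compact subsets of $I$. Here and below, we use the smooth structure of the leaf space.

Next, we find a hyperbolic fixed point. By (\ref{eqn:similarity}), the function $\sum_nJ(p,X^{-n})$ is integrable, so it is finite at some $p$. By the usual distortion estimate, the derivatives of the holonomies along $X^{-n}$ tend to zero uniformly on an interval $I_0$ about $p$. By minimality, finitely many holonomy maps suffice to send every short interval into $I_0$. So some holonomy map is a contraction of $I_0$. Conjugating it, we obtain $f\in\Pi'$ with a hyperbolic fixed point in $I$.

Take a smooth coordinate $x$ near this point with $f(x)=\kappa_0x$, $0<\kappa_0<1$. Note that $\tau_n(0)\neq0$. For small $\epsilon>0$, choose $k_n$ such that $\kappa_0\epsilon\leq\kappa_0^{-k_n}|\tau_n(0)|\leq\epsilon$. A subsequence of $f^{-k_n}\tau_nf^{k_n}$ converges near $0$ to $x\mapsto x+s$ with $0<|s|\leq\epsilon$. In the coordinate $D$, these maps are affine and their slopes tend to $1$. Hence $D(x+s)-D(x)$ is independent of $x$. Since $\epsilon$ is arbitrary, $D$ is an affine function of $x$ near $0$. By minimality, it is a smooth coordinate everywhere.
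\end{proof}

\subsection{Actions without invariant measure}\label{sec:induced}

\begin{prop}\label{prop:induced}
If $\rho$ preserves no probability measure, then $\cF$ is transversely affine, and $\rho$ is induced from a volume-preserving action of a cocompact closed subgroup containing $R$.
\end{prop}
\begin{proof}
{\it Step 1: $\cF$ is transversely affine.}
The stabilizer of the section $\alpha$ of $\cA_\nu$ maps onto $\fg/\fr$, so it contains a Levi subalgebra. Let $\fl$ be the ideal generated by the nilpotent elements of this subalgebra. It fixes $\alpha$ by Proposition \ref{prop:section}, and $G/L$ is amenable. If $\alpha$ were not $G$-invariant, then $L$ would preserve a volume by Lemma \ref{lemma:form}, and $G/L$ would fix an $L$-invariant probability measure. So $\alpha$ is invariant and smooth.

Holonomy maps are now affine. By Lemma \ref{lemma:contraction}, $J(p,X^{-n})$ tends to zero uniformly, and hence exponentially. The higher derivatives of the holonomy along $X^{-n}$ decay exponentially as well. Write this holonomy as $y\mapsto yg_n(y)$, and let $\bar g_n$ be the projection of $g_n$ to $G/R$. Since $X\in\fr$, the map $\bar g_n$ is a product of $n$ maps, the $k$-th of which is exponentially close to the constant $e$ in each $C^r$ norm as $k$ grows. So $\bar g_n$ is bounded in the $C^\infty$ topology, uniformly in $n$ and in the base point. Similarly, by (\ref{eqn:RN}), this holonomy multiplies $m$ by $e^{-n}$ up to a bounded factor.

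\medskip\noindent
{\it Step 2: any bounded $R$-invariant Borel function $f_0$ agrees $\mu$-almost everywhere with a function on $Z_R$.}
It suffices to show that $f(p)=\int f_0(pg)\varphi(g)\,dg$ agrees almost everywhere with a smooth function, for each $\varphi\in C_c^\infty(G)$. The functions $\Phi(p):g\mapsto f(pg)$ lie in a compact subset of $C^\infty(G/R)$. Let $x_0$ be a Lebesgue point of $\Phi$ on an interval with respect to $m$.

Take a subsequence along which $x_0X^n$ converges to a point $p$. Slide a short interval $I$ about $p$ along the leaves to the $Y$-orbit of $x_0X^n$, and apply the holonomy along $X^{-n}$. We obtain maps $h_n(y)=yg_n(y)$ from $I$ onto intervals which contain $x_0$ and shrink to it. They satisfy the bounds in Step 1. So $\Phi\circ h_n$ converges to $\Phi(x_0)$ in measure, and we may assume that $\bar g_n$ converges to a smooth map $\bar g$. Hence
\[
f(yg)=\Phi(x_0)\bigl(\bar g(y)^{-1}g\bigr)
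\]
for almost every $y\in I$ and all $g\in G$. By minimality, the translates of a flow box about $I$ cover $M$. This proves the claim.

\medskip\noindent
{\it Step 3.}
The flow $X^t$ preserves each fiber of $M\to Z_R$. If the fibers were contained in orbits, it would multiply their volumes by $e^{-t}$. So $Z_R=G'\bsl G$ for a closed subgroup $G'\supset R$, and $\rho$ is induced from the action of $G'$ on a fiber $M'$.

The densities $d(g_*\mu)/d\mu$ are $R$-invariant, so they are functions on $Z_R$ by Step 2. Hence the conditional expectation onto $Z_R$ with respect to $\mu$ commutes with $G$. It then commutes with convolutions along $G$, and such convolutions are continuous on the homogeneous space $Z_R$. So it maps continuous functions to continuous functions. Evaluation at the base point of $Z_R$ gives a $G'$-invariant probability measure on $M'$.

The identity component of $G'$ is non-unimodular, and its action on $M'$ has codimension one and is transversely affine. It is not an extension of any $\rho_a$, since $\cF_\Gamma$ has non-zero Godbillon--Vey class and so is not transversely affine. By Propositions \ref{prop:nonclosed} and \ref{prop:closed}, it preserves a volume. By minimality this volume is unique up to a constant, so $G'$ preserves it.
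\end{proof}

\section{Classification of extensions}\label{sec:extension}

In this section, we show that an extension of $\rho_a$ with $a\neq0$ is a twisted product, and we finish the proof of the main theorem.

Let $X,S,U$ be the basis of $\psl$ with $[X,S]=S$, $[X,U]=-U$ and $[S,U]=2X$, so that $X$ and $S$ generate $\rho_0$. Let $X^*,S^*,U^*$ be the dual coframe on $M_\Gamma$. We need two more facts on $\rho_a$.

\begin{thm}[{\cite[Section 3]{As}, \cite[Chapter IV]{Gh}}]\label{thm:periods}
Let $a\in\Delta_\Gamma$.
\begin{enumerate}
\item The flows $\rho_0(\cdot,X^t)$ and $\rho_a(\cdot,X^t)$ are topologically equivalent by a map homotopic to the identity. There is $\lambda>0$ such that a closed orbit $\gamma$ of period $\tau$ is sent to one of period $\lambda(\tau+\langle a,\gamma\rangle)$.
\item For any volume on $M_\Gamma$, there is a smooth closed one-form $\vartheta$ such that $\cL_\xi\vartheta=-d(\dv\xi)$ for every generator $\xi$ of $\rho_a$.
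\end{enumerate}
\end{thm}

We also use standard properties of the flow $\rho_0(\cdot,X^t)$. Its closed orbits span $H_1(M_\Gamma,\RR)$, some of them are null-homologous, and each of them is freely homotopic to the inverse of a closed orbit with the same period. In particular, the modular character is not closed for $\rho_a$.

\subsection{Splitting of the group}

\begin{prop}\label{prop:split}
If $\rho$ is an extension of $\rho_a$ with $a\neq0$, then $G\cong\GA\times K$.
\end{prop}
\begin{proof}
The group $K$ has a lattice, so $\chi(\fk)=0$. Lifting $\omega$ and $Y$ from $M_\Gamma$, we can apply Lemma \ref{lemma:flat} to $\fk$. Both $A$ and $dA$ vanish on $\fk$. So $A$ descends to a flat $\fo$-valued form on $M_\Gamma$, which takes the constant values $\psi:\ga\to\fo$ on the generators of $\rho_a$. We claim that $\psi=0$. Put $w=\psi(X)$.

Suppose that $\psi(S)\neq0$. Then $1$ is an eigenvalue of $\ad w$. So the largest absolute value $r$ of the real parts of its eigenvalues is positive. Along a closed orbit of period $\tau$, the holonomy of the flat connection $d+\ad A$ is $\exp(-\tau\ad w)$. The maximum of $\bigl|\log|z|\bigr|$ over its eigenvalues $z$ is $r\tau$. This number does not change under conjugation or inversion. So closed orbits in mutually inverse free homotopy classes have the same period for $\rho_a$. By Theorem \ref{thm:periods}, $a$ vanishes on all closed orbits, contrary to $a\neq0$.

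Suppose that $\psi(S)=0$ and $w\neq0$. Take any smooth extension $\tilde\chi$ of the modular character of $\rho_a$, and write $A=\tilde\chi w+\theta$, where $\theta$ is a section of $\nu^*\otimes\fo$. Flatness gives
\[
(\cL_\xi\tilde\chi)w+\cL_\xi\theta+\chi(\xi)[w,\theta]=0\qquad(\xi\in\ga).
\]
Project this equation to the generalized kernel of $\ad w$. Choose a basis $w=w_1,\dots,w_k$ of this space such that $[w,w_j]$ is a combination of $w_1,\dots,w_{j-1}$. Let $\theta_j$ be the components of $\theta$. By (\ref{eqn:similarity}), $\nu^*$ has no non-zero invariant section. So $\theta_k,\dots,\theta_2$ vanish successively. Then $\tilde\chi+\theta_1$ is invariant and hence closed, a contradiction.

Thus $\psi=0$, and $\fg$ is the sum of $\fk$ and its centralizer. The centralizer is a central extension of $\ga$. If $X$ and $S$ are lifted to it, then $X$ and $[X,S]$ span a copy of $\ga$ complementary to $\fk$.
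\end{proof}

\subsection{Twisted products}

\begin{lemma}\label{lemma:connection}
Let $\cP\to M_\Gamma$ be a principal bundle with compact structure group. Any smooth flat connection on $\cP$ along $\cF_\Gamma$ is the restriction of $\nabla+X^*b$, where $\nabla$ is a flat connection and $b$ is a $\nabla$-parallel section of $\ad\cP$.
\end{lemma}
\begin{proof}
The given connection lifts $\rho_0$ to $\cP$. Its extensions to connections over $M_\Gamma$ are the sections of an affine bundle with $\cE=\nu^*\otimes\ad\cP$ and rate $1$. For a smooth section $\alpha_0$, put $\cL_S\alpha_0=U^*f$. Equation (\ref{eqn:Lie}) becomes $\cL_S\alpha_t=U^*\,(X^{-t})^*f$. By the mean ergodic theorem, the time averages of $(X^{-t})^*f$ converge in $L^2$ to an $X$-invariant section $b$. It is $S$-invariant by Mautner's lemma. Hence $(\exp sS)^*\alpha=\alpha+sU^*b$.

So the orbit of $\alpha$ lies on the line $\alpha+\RR U^*b$, and the smooth section $\bar\alpha$ lies on it too. Since $\cL_S\bar\alpha=U^*b$, both $b$ and $\alpha$ are smooth. The covariant derivative of $b$ is an invariant section of $\cE$, so it vanishes. The curvature of $\alpha$ is $S^*\wedge U^*\,b$, and $dX^*=-2S^*\wedge U^*$. Therefore $\nabla=\alpha+X^*b/2$ is flat, and $b$ is parallel for it. The pair $(\nabla,-b/2)$ has the required property.
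\end{proof}

\begin{prop}\label{prop:twisted}
An extension of $\rho_a$ with $a\neq0$ is conjugate to a twisted product over $\rho_a$.
\end{prop}
\begin{proof}
We have $G=\GA\times K$. Let $\Lambda$ be the stabilizer in $K$ of some point, and $\cP\subset M$ the set of fixed points of $\Lambda$. The stabilizers in $K$ are constant along $\GA$-orbits. So their covolume is $G$-invariant and continuous, and hence constant. It follows that the stabilizer of each point of $\cP$ is exactly $\Lambda$. Since $\cP$ is closed and $\GA$-invariant, it meets every fiber of $M\to M_\Gamma$. It meets each of them in a free orbit of $C=N_K(\Lambda)/\Lambda$, and $C$ is compact.

We check that $\cP$ is a smooth principal $C$-bundle. Along a local section of $M\to M_\Gamma$ through a point of $\cP$, generators of $\Lambda$ extend to a smooth family of $r$-tuples generating the stabilizers. Each tuple is conjugate to an element of $\Lambda^r$. Since $\Lambda$ is cocompact, the $K$-conjugacy classes of elements of $\Lambda^r$ are closed submanifolds of $K^r$ and form a locally finite family. So our tuples stay in one class, and the conjugating element can be chosen smoothly. This gives smooth local sections of $\cP$.

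The map $(p,\Lambda k)\mapsto pk$ identifies $\cP\times_C(\Lambda\bsl K)$ with $M$. The action of $\GA$ on $\cP$ defines a flat connection along $\cF_\Gamma$, which is the restriction of $\nabla+X^*b$ by Lemma \ref{lemma:connection}. Let $\chi_a$ and $\Omega_a$ be the leafwise forms $\chi$ and $\Omega$ for $\rho_a$. With respect to $U^*\wedge\Omega_a$, a generator $\xi$ of $\rho_a$ has divergence $X^*(\xi)-\chi_a(\xi)$. By Theorem \ref{thm:periods}, the function $\vartheta(\xi)+\dv\xi$ is constant. So the leafwise closed form $X^*+\vartheta$ is constant on the generators, and it equals $c\chi_a$ on $T\cF_\Gamma$ for some $c\in\RR$.

Thus our connection along $\cF_\Gamma$ differs from the flat connection $\nabla-\vartheta b$ by $c\chi_ab$, and $b$ is parallel for the latter connection. Its holonomy gives $\sigma$, and the section $cb$ gives $v$, up to sign.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
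Minimality is Proposition \ref{prop:minimal}. Every action is covered by Proposition \ref{prop:nonclosed}, \ref{prop:closed} or \ref{prop:induced}, and in each case $\cF$ is transversely projective. For an extension of $\rho_a$, the group $G$ permutes the normalized Haar measures on the fibers. So the extension preserves a probability measure, and it preserves a volume if and only if $\rho_a$ does, i.e., $a=0$. Together with Proposition \ref{prop:twisted}, this shows that exactly one of the three cases holds.
\end{proof}

In the second case, $\fk$ is the only ideal contained in $\ker\chi$ with quotient $\ga$. Indeed, the image of $\fk$ in such a quotient commutes with $X$ and lies in $\ker\chi$, so it is zero. Hence any conjugacy descends to the base, and $\rho$ determines $\rho_a$ up to conjugacy.

Corollary \ref{cor:amenable} is now immediate. If $H^1(M,\RR)=0$, then $\chi$ is not closed, and $M$ does not fiber over any $M_\Gamma$ with $H^1(M_\Gamma,\RR)\neq0$. So Corollary \ref{cor:betti} follows from Proposition \ref{prop:nonclosed}.

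\appendix

\section{Actions of completely solvable groups}

In this section, we prove Theorem \ref{thm:solvable}. Let $G$ be completely solvable. By Propositions \ref{prop:nonclosed} and \ref{prop:twisted}, it remains to show that $\rho$ is homogeneous when $\chi$ is closed. We will conjugate $\Pi=\pi_1(M)$ into a finite-dimensional group.

By Proposition \ref{prop:closed}, the leaves in $\tilde M$ are simply connected, so $D:\tilde M\to\RR$ is a principal $G$-bundle. Trivialize it by an orbit of $Y$. Then $\Pi$ acts on $\tilde M=\RR\times G$ by
\[
\gamma(y,g)=(\ell_\gamma(y),c_\gamma(y)g),\qquad c_{\gamma\delta}=(c_\gamma\circ\ell_\delta)\,c_\delta,
\]
and $\ell_\gamma'=e^{-\chi(c_\gamma)}$ by (\ref{eqn:slope}). We will change the trivialization by maps $\RR\to\ker\chi$, which preserves the last relation.

\begin{lemma}\label{lemma:polynomial}
Let $\lambda$ be a character such that each $\sigma_\gamma=e^{\lambda(c_\gamma(y))}$ is independent of $y$. Let $(b_\gamma)_{\gamma\in\Pi}$ be smooth functions on $\RR$ such that $b_{\gamma\delta}-b_\gamma\circ\ell_\delta-\sigma_\gamma b_\delta$ are polynomials of bounded degree. Then there is a smooth function $f$ such that $b_\gamma+f\circ\ell_\gamma-\sigma_\gamma f$ are polynomials of bounded degree.
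\end{lemma}
\begin{proof}
For large $k$, the formula
\[
\gamma(y,g,v)=\Bigl(\ell_\gamma(y),\ c_\gamma(y)g,\ (\ell_\gamma')^{-k}\bigl(\sigma_\gamma v+b_\gamma^{(k)}(y)\bigr)\Bigr)
\]
defines an action of $\Pi$. The quotient is an affine bundle over $M$ with a $G$-action. The function $e^{(\lambda+k\chi)(g)}$ is a section of the associated line bundle. Since $\rho$ preserves a volume, the rate is $\lambda(X)+k$. If $k$ is large, Proposition \ref{prop:section} gives a smooth invariant section. This is a function $v(y)$ with $(\ell_\gamma')^kv\circ\ell_\gamma=\sigma_\gamma v+b_\gamma^{(k)}$. Take $f$ with $f^{(k)}=-v$.
\end{proof}

\begin{lemma}\label{lemma:constant}
The trivialization can be chosen so that each $c_\gamma$ is constant modulo $N$.
\end{lemma}
\begin{proof}
The kernel $\Pi_0$ of $\ell$ embeds in $G$, so $\Pi$ is solvable. Since $M$ is closed and aspherical, $\Pi$ is polycyclic \cite{Bi}. Let $\Pi_1$ be its Fitting subgroup. It is nilpotent, and $\Pi/\Pi_1$ is virtually abelian. As $\ell(\Pi)$ is non-abelian, $\ell(\Pi_1)$ is a non-trivial group of translations.

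For $(y,g)\in\tilde M$, consider the span of the vectors $\log(g^{-1}c_\gamma(y)g)$ with $\gamma\in\Pi_0\cap\Pi_1$. It depends only on the image of $(y,g)$ in $M$. Its dimension is semi-continuous and $G$-invariant, and hence constant. So we obtain a continuous equivariant map from $M$ to a Grassmannian of $\fg$. A connected triangular group has a fixed point in every non-empty closed invariant subset of a Grassmannian. By minimality, the map is constant and its value is an ideal $\fl$. The algebra $\ad\fl$ lies in the Lie algebra of the Zariski closure of the nilpotent group $\{\Ad c_\gamma(y)\mid\gamma\in\Pi_0\cap\Pi_1\}$. So $\fl$ is nilpotent, and $\fl\subset\fn$.

The group $G/N$ is a vector group, and the component $\chi(c_\gamma)$ is already constant. We treat the other components $p_\gamma=\lambda(c_\gamma)$ one at a time, where $\lambda$ is a character vanishing on $N$. A change of trivialization adds a coboundary $f\circ\ell_\gamma-f$ to $p_\gamma$. By Lemma \ref{lemma:polynomial}, we may assume that the $p_\gamma$ are polynomials of bounded degree.

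They vanish on $\Pi_0\cap\Pi_1$. So, for $\gamma\in\Pi_1$, the polynomial $p_\gamma=p_s$ depends only on the translation $s=\ell_\gamma$, and
\[
p_s(y+t)-p_s(y)=p_t(y+s)-p_t(y).
\]
If the maximal degree $k$ of the $p_s$ is positive, then the coefficient of $y^k$ in $p_s$ is proportional to $s$. It is removed by the coboundary of a multiple of $y^{k+1}$. So we may assume that $p_\gamma$ is constant for $\gamma\in\Pi_1$.

Since $\Pi_1$ is normal, $p_\gamma(y+s)-p_\gamma(y)$ is then constant for all $\gamma\in\Pi$ and $s\in\ell(\Pi_1)$. So every $p_\gamma$ is affine. The slopes satisfy $p'_{\gamma\delta}=p'_\gamma\ell'_\delta+p'_\delta$. They form a cocycle of the virtually abelian group $\Pi/\Pi_1$, twisted by a non-trivial positive character. Such a cocycle has the form $b(\ell'_\gamma-1)$, and it is removed by the coboundary of $by$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvable}]
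Let $\fn=\fn^1\supset\fn^2\supset\cdots$ be the lower central series. Let $P_d$ be the group of maps $y\mapsto\exp\bigl(\sum_j\xi_j(y)\bigr)g$, where $g\in G$ and $\xi_j$ is an $\fn^j$-valued polynomial of degree at most $dj$. Then $\GA\ltimes P_d$ is a simply connected completely solvable Lie group. It acts on $\RR\times G$ and commutes with $G$.

Take ideals $\fn=\fn_0\supset\fn_1\supset\cdots\supset0$ of $\fg$ with one-dimensional quotients. Suppose that $c_\gamma=u_\gamma q_\gamma$ for all $\gamma$, with $u_\gamma:\RR\to N_i$ and $q_\gamma\in P_d$. For $i=0$, this holds by Lemma \ref{lemma:constant}. Let $b_\gamma$ be the class of $u_\gamma$ in $N_i/N_{i+1}\cong\RR$, and let $\lambda$ be the weight of $\fg$ on $\fn_i/\fn_{i+1}$. Then $b_{\gamma\delta}-b_\gamma\circ\ell_\delta-\sigma_\gamma b_\delta$ is the class of $(q_\gamma\circ\ell_\delta)q_\delta q_{\gamma\delta}^{-1}\in P_d$, so Lemma \ref{lemma:polynomial} applies. After a change of trivialization, the same decomposition holds with $i+1$ and a larger $d$. By induction, we may assume that $\Pi\subset\GA\ltimes P_d$.

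A discrete subgroup of a simply connected completely solvable group is cocompact in a closed connected subgroup \cite{Sa,Wi}. Let $H$ be such a subgroup for $\Pi$. The closed aspherical manifolds $\Pi\bsl H$ and $M$ have the same fundamental group, and hence the same dimension. The group $H$ acts properly on $\tilde M$, since $\Pi$ does. It has no non-trivial compact subgroups, so it acts freely, and hence simply transitively. Identify $\tilde M$ with $H$. The action of $G$ commutes with left translations, so it is given by right translations.
\end{proof}

\section{A non-homogeneous volume-preserving action}

In this section, we prove Theorem \ref{thm:example}. Let $V$ be the adjoint representation of $\PSL$, with the basis $e_X,e_S,e_U$ corresponding to $X,S,U$. Take a torsion-free cocompact lattice $\Gamma_0$ of $\PSL$ which preserves a lattice $V_\ZZ\subset V$. For example, we can use a subgroup of finite index in the integral orthogonal group of $x^2+y^2-3z^2$. The manifold
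\[
M=(\Gamma_0\ltimes V_\ZZ)\bsl(\PSL\ltimes V)
\]
is a torus bundle over $M_0=\Gamma_0\bsl\PSL$. We deform the homogeneous action of $G=\GA\ltimes V$ on $M$.

Pull back a non-zero harmonic one-form $\vartheta$ on $\Gamma_0\bsl\mathbb{H}^2$ to $M_0$. Put $u=\vartheta(X)$ and $v=\vartheta(S)=\vartheta(U)$. Closedness gives $Xv-Su=v$ and $Sv-Uv=2u$, and coclosedness gives $2Xu+Sv+Uv=0$. So $Xu+Sv=u$. Define
\[
X'=X+ue_X+ve_S,\qquad S'=S+ve_X-ue_S.
\]
Then
\[
[X',S']=S+(Xv-Su)e_X-(Xu+Sv)e_S=S',
\]
and the brackets with $V$ are unchanged. These fields have divergence zero. So $X'$, $S'$ and $V$ generate a volume-preserving codimension-one action of $G$.

Suppose that it is homogeneous. Then there is a transverse field $Y$ such that $\fg+\RR Y$ is a Lie algebra. Since $V\subset[\fg,\fg]$, we have $[V,Y]\subset\fg$. Hence the coefficients of $X,S,U$ in $Y$ have constant derivatives along $V$, and by compactness they are constant on fibers. The same argument then applies to the coefficients of $e_X,e_S,e_U$.

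So $Y$ projects to a field $\bar Y$ on $M_0$, which spans a Lie algebra with $X$ and $S$. The operator $\ad S$ is nilpotent on this algebra. Hence the coefficients of $\bar Y$ are polynomial along horocycles. They are bounded and horocycles are dense, so they are constant. Thus we may assume that $Y=U+f_Xe_X+f_Se_S+f_Ue_U$, with functions on $M_0$ as coefficients.

The field $[X',Y]+Y$ is tangent to the fibers, so it belongs to $V$. Its $e_U$-coefficient $Xf_U-u$ is therefore constant. This constant is zero, since $u$ has mean zero. So the integral of $\vartheta$ over every closed geodesic vanishes, and $\vartheta$ is exact. This contradicts the choice of $\vartheta$. \qed

\end{document}
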